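# The minimum degree threshold for tight Hamilton cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $1\le d<k$ we determine asymptotically the minimum $d$-degree that forces a tight Hamilton cycle in a $k$-uniform hypergraph. This proves the conjecture of Lang and Sanhueza-Matamala that a construction of Han and Zhao is optimal. We also determine the threshold for minimum *positive* $d$-degree, for all $d$ and $k$. The main new tool is a sharp mountain-pass inequality for product measures.

## 1. Introduction

A *tight Hamilton cycle* in a $k$-graph $H$ is a cyclic ordering of its vertices in which every $k$ consecutive vertices form an edge. The degree $\deg(S)$ of a vertex set $S$ is the number of edges containing it, and $\delta_d(H)$ is the minimum degree of a $d$-set. Let $h_d(k)$ be the infimum of those $\delta$ such that, for all large $n$, every $n$-vertex $k$-graph with $\delta_d(H)\ge\delta\binom{n-d}{k-d}$ has a tight Hamilton cycle. Dirac's theorem gives $h_1(2)=1/2$. The problem for hypergraphs goes back to Katona and Kierstead [5].

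For $r\ge0$ put
$$
b_r=\min_{0\le p\le1}\ \max_j\ \mathbb P(\mathrm{Bin}(r,p)=j)
=\binom r{\lfloor r/2\rfloor}\frac{\lceil r/2\rceil^{\lceil r/2\rceil}(\lfloor r/2\rfloor+1)^{\lfloor r/2\rfloor}}{(r+1)^r}. \tag{1}
$$
The second equality is checked in Section 2. Han and Zhao [3] proved that $h_d(k)\ge1-b_{k-d}$. Lang and Sanhueza-Matamala conjectured that equality always holds ([6, Conjecture 11.2], [7, Conjecture 2.3]), and in [7] they call this the central conjecture in the area.

### Previous results

Write $r=k-d$. The conjecture was known in the following cases.

- $r=1$, with threshold $1/2$: Rödl, Ruciński and Szemerédi [17].
- $r=2$, with threshold $5/9$: Reiher, Rödl, Ruciński, Schacht and Szemerédi [16] for $k=3$, and Polcyn et al. [14] for $k=4$. The general case is due to Polcyn, Reiher, Rödl and Schülke [15] and, independently, Lang and Sanhueza-Matamala [6].
- $r=3$, with threshold $5/8$: Lang, Schacht and Volec [8].
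- $r$ odd and $d\ge2rb_r$: Lin, Wang, Zhang and Zhou [9].

For all parameters, [6] gives $h_d(k)\le2^{-1/r}$. These results leave open every case with even $r\ge4$, and also the vertex-degree case $d=1$ for every $k\ge5$.

### New results

We prove the conjecture in full.

**Theorem 1.** *For all $1\le d<k$ we have $h_d(k)=1-b_{k-d}$.*

For example, $h_{k-4}(k)=409/625$ for all $k\ge5$, and $h_1(k)=1-(1+o(1))\sqrt{2/(\pi k)}$ as $k\to\infty$.

Call a vertex set *supported* if it lies in an edge. The *minimum positive $d$-degree* $\delta_d^+(H)$ is the minimum degree of a supported $d$-set. Define $h_d^+(k)$ like $h_d(k)$, but using $\delta_d^+$ and considering only $k$-graphs without isolated vertices.

For $d=k-1$, the positive degree threshold for perfect matchings was found by Halfpap and Magnan [2], and made exact for all $k$ by Mycroft and Zárate-Guerén [12]. The latter authors also proved that $h^+_{k-1}(k)=1-1/k$ [13]. An exact version of this is due to Letzter and Ranganathan (see [12]). We determine the threshold for every $d$.

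**Theorem 2.** *For all $1\le d<k$ we have $h_d^+(k)=\max\{1-b_{k-d},\ (1-1/k)^{k-d}\}$.*

### Method

Earlier proofs select the largest tight component in the link of each $d$-set. They must then show that these components meet one another and contain large fractional matchings. As noted in [9], density alone does not force them to meet when $r$ is even, and the matching step there requires $d$ to be large.

We select a component differently. We deform the uniform measure on $r$-tuples through product measures to a point mass, keeping the probability of a non-edge below $b_r$. We prove that the component in which we land does not depend on the deformation (Section 3). The same result yields the fractional matchings (Section 4). We then obtain the cycle from the embedding theorem of Lang and Sanhueza-Matamala [7], which is the only substantial result that we quote (Sections 5 and 6).

Some ingredients are familiar. The reduction to two-point distributions is classical, and a reduction to weighted cubes underlies Harper's isoperimetric theorem for Hamming graphs [4], which was used in [9]. Our copying step is in the spirit of Zykov symmetrisation. Inequality (6) is a weighted local LYM inequality. The use of Farkas' lemma in Section 5 follows [1] and [12].

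## 2. The constant and the lower bounds

Take the min–max in (1) as the definition of $b_r$. Then $b_0=1$. Also $b_r\le b_{r-1}$, since each point probability of $\mathrm{Bin}(r,p)$ is an average of two point probabilities of $\mathrm{Bin}(r-1,p)$.

The min–max was evaluated by Mattner [10], and we recall the short argument. The integer $j\in\{0,\dots,r\}$ is a mode of $\mathrm{Bin}(r,p)$ when $j\le(r+1)p\le j+1$. On this interval $\mathbb P(\mathrm{Bin}(r,p)=j)$ is unimodal in $p$, so it is smallest at an endpoint. Hence $b_r=\min_{0\le j\le r}a_j$, where
$$a_j=\binom rj\frac{j^j(r+1-j)^{r-j}}{(r+1)^r}$$
is the largest point probability at $p=j/(r+1)$. We have $a_{j+1}/a_j=e_j/e_{r-j}$, where $e_0=1$ and $e_j=(1+1/j)^j$. Since $e_j$ is increasing, the minimum occurs at $j=\lceil r/2\rceil$. This gives (1).

Now let $r=k-d$. The following two constructions give the lower bounds in Theorems 1 and 2. Neither has isolated vertices for large $n$.

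**The construction of Han and Zhao [3].** Let $p=\lceil r/2\rceil/(r+1)$ and $j=\lceil kp\rceil$. Fix a set $A$ of $\lfloor pn\rfloor$ vertices, and take as edges all $k$-sets $e$ with $|e\cap A|\ne j$. Every $d$-set has degree at least $(1-b_r-o(1))\binom nr$. Along a tight Hamilton cycle, $|e\cap A|$ would change by at most one at each step and would have average $k|A|/n\in(j-1,j+1)$. It would therefore take the value $j$, which is impossible.

**The construction of Halfpap and Magnan [2].** Fix a set $A$ of $\lfloor n/k\rfloor+1$ vertices, and take all $k$-sets $e$ with $|e\cap A|\le1$. Every supported $d$-set has degree at least $((1-1/k)^r-o(1))\binom nr$. Along a tight Hamilton cycle, the average of $|e\cap A|$ would exceed $1$, which is impossible.

## 3. A mountain-pass inequality

A *box* of dimension $m$ is a product $\Omega=\Omega_1\times\dots\times\Omega_m$ of nonempty finite sets. A box of dimension $0$ is a single point. Two points are *adjacent* if they differ in exactly one coordinate.

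A *measure* on a box always means a product probability measure $\mu=\mu_1\times\dots\times\mu_m$. The measures form a product of simplices, and a *path* of measures is a continuous path in this space. We write $\delta_x$ for the point mass at $x$. For $x\in\{0,1\}^m$, we write $|x|$ for the number of ones in $x$.

A *separation* is a function $f:\Omega\to\{-1,0,1\}$ such that $f(x)f(y)\ne-1$ whenever $x$ and $y$ are adjacent. Its *cost* under $\mu$ is
$$c(f,\mu)=\mu(f^{-1}(0)).$$

**Theorem 3.** *Let $f$ be a separation of a box of dimension $m\ge1$, and suppose that $f(x)=-1$ and $f(y)=1$. Then every path of measures from $\delta_x$ to $\delta_y$ contains a measure $\mu$ with $c(f,\mu)\ge b_{m-1}$.*

The bound is sharp for $m\ge2$. To see this, take $f(x)=\operatorname{sgn}(|x|-\lfloor m/2\rfloor)$ on $\{0,1\}^m$, and let all coordinates be $\mathrm{Bernoulli}(p)$ with $p$ running from $0$ to $1$.

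### 3.1. Three elementary tools

**Slices.** Two separations $f,g$ of the same box are *compatible* if $f(x)g(x)\ne-1$ for all $x$. Fixing $x_i=a$ in a separation $f$ gives a separation of one dimension less, called a *slice*. We equip it with the product of the remaining factors of $\mu$.

Slices in the same direction are compatible. Conversely, pairwise compatible separations can be stacked to form a separation of one dimension more. The cost of $f$ is the $\mu_i$-average of the costs of its slices in direction $i$. In particular, it is linear in $\mu_i$.

**Descent.** For $i=1,\dots,m$ in turn, choose an element $a$ in the support of $\mu_i$ whose slice currently has least cost, and move $\mu_i$ linearly to $\delta_a$. We call the resulting path a *descent*. The cost never increases along it, and it ends at $\delta_x$ for some $x$ in the support of $\mu$. If the initial cost is less than $1$, then $f(x)\neq0$.

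**Two-point reduction.** Let $\nu$ be a distribution on a finite set, and let $\Phi,\Psi$ be linear functionals. Then there is a distribution $\nu'$, supported on at most two elements, with $\Phi(\nu')=\Phi(\nu)$ and $\Psi(\nu')\le\Psi(\nu)$. Indeed, the distributions with the given value of $\Phi$ form a polytope defined by nonnegativity and two equations, and $\Psi$ is minimised at a vertex.

### 3.2. The sign of a separation

Put $b_{-1}=1$. Let $m\ge 0$, and suppose that Theorem 3 holds in all dimensions from $1$ to $m$. Let $f$ be a separation of dimension $m$ with $c(f,\mu)<b_{m-1}$.

Consider the points $x$ for which $\delta_x$ is joined to $\mu$ by a path whose cost stays below $b_{m-1}$. Descent provides such a point. All such points have $f(x)\ne0$, and by Theorem 3 they have the same value of $f$. We call this value the *sign* $\sigma(f,\mu)\in\{-1,1\}$. It has the following properties.

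- **(S1)** The sign is constant along paths whose cost stays below $b_{m-1}$. In particular, it is locally constant in $\mu$.
- **(S2)** The sign is the value of $f$ at the end of any descent. Hence $f$ takes this value on the support of $\mu$, and the sign is unaffected by renaming elements of $\Omega_i$, or by adding or deleting elements of measure zero.
- **(S3)** Every slice of cost less than $b_{m-1}$ has sign $\sigma(f,\mu)$.

The first two are immediate. For (S3), let the slice be $x_i=a$. Its sign is defined because $b_{m-1}\le b_{m-2}$. Move $\mu_i$ linearly to $\delta_a$, and then follow a descent in the slice. The cost stays below $b_{m-1}$ throughout, so the two signs agree.

We prove Theorem 3 together with the following statement.

**Theorem 4.** *Let $f_0,f_1$ be compatible separations of a box of dimension $r\ge0$. If $c(f_0,\mu)<b_r$ and $c(f_1,\mu)<b_r$, then $\sigma(f_0,\mu)=\sigma(f_1,\mu)$.*

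Theorem 4 is trivial for $r=0$. The next two subsections form an induction that proves both theorems.

### 3.3. Theorem 4 in dimension $r$ implies Theorem 3 in dimension $r+1$

Let $f$ have dimension $r+1$, and suppose that $c(f,\mu)<b_r$. By averaging, some slice in the last direction has cost less than $b_r$. By Theorem 4, all such slices have the same sign, which we denote by $\tau(\mu)$.

Under a small change of $\mu$, such a slice still has cost less than $b_r$, and it keeps its sign by (S1). So $\tau$ is locally constant on $\{\mu:c(f,\mu)<b_r\}$. Moreover, $\tau(\delta_x)=f(x)$ whenever $f(x)\neq0$. Hence no path in this set joins point masses at which $f$ has opposite values.

### 3.4. The inductive step for Theorem 4

Let $r\ge1$. Assume Theorem 3 in dimensions at most $r$, so that signs are defined in these dimensions. Assume also Theorem 4 in dimension $r-1$.

A *conflict* is a triple $(f_0,f_1,\mu)$ of dimension $r$ in which $f_0,f_1$ are compatible separations, both costs are less than $b_r$, and
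$$\sigma(f_0,\mu)=-1,\qquad\sigma(f_1,\mu)=1.$$
Its *value* is the larger of the two costs. Suppose for a contradiction that a conflict exists.

**Step 1: an optimal conflict on the cube.** For each $i$ in turn, apply the two-point reduction to $\mu_i$, with the two costs as the functionals. Neither cost increases along the segment from the old factor to the new one, so the signs are preserved by (S1).

Now delete all elements of measure zero. If some $\Omega_i$ is left with one element, add a copy of it with measure zero. By (S2) we obtain a conflict on $\{0,1\}^r$ of no greater value.

There are finitely many pairs of separations of $\{0,1\}^r$. For each pair and each $L'<b_r$, the measures giving a conflict of value at most $L'$ form a compact set, by (S1). So conflicts on $\{0,1\}^r$ attain a minimum value $L<b_r$. Call those of value $L$ *optimal*.

**Step 2: the structure of an optimal conflict.** Take an optimal conflict and fix $i\in[r]$. For $a,j\in\{0,1\}$, let $f_{aj}$ be the slice $x_i=a$ of $f_j$, and let $c_{aj}$ be its cost.

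For each $j$, at least one of $c_{0j},c_{1j}$ is at most $L$. If $c_{aj}\le L$, then $f_{aj}$ has the same sign as $f_j$, by (S3). For each $a$, the slices $f_{a0}$ and $f_{a1}$ are compatible. Since $L<b_{r-1}$, Theorem 4 in dimension $r-1$ shows that at most one of $c_{a0},c_{a1}$ is at most $L$. Hence either
$$c_{00},c_{11}\le L<c_{01},c_{10}, \tag{2}$$
or $c_{01},c_{10}\le L<c_{00},c_{11}$.

Call the conflict *normalised* if (2) holds for every $i$. We can normalise any optimal conflict by exchanging the names $0$ and $1$ in suitable coordinates. Note that, given $\mu$, either one of $f_0,f_1$ already determines which alternative holds for each $i$.

Suppose now that the conflict is normalised. Put $p_i=\mu_i(1)$ and $q_i=1-p_i$, and set
$$u=L-c_{00},\qquad v=L-c_{11},\qquad \alpha=c_{10}-L>0,\qquad \beta=c_{01}-L>0.$$
The two costs are $L-q_iu+p_i\alpha$ and $L+q_i\beta-p_iv$, and both are at most $L$. It follows that $0<p_i<1$ and $u,v>0$. With $\gamma=\min\{\alpha,\beta\}$, it also follows that
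$$\frac\gamma v\le\frac\beta v\le\frac{p_i}{q_i}\le\frac u\alpha\le\frac u\gamma. \tag{3}$$

Each of $f_{01},f_{10}$ is compatible with both $f_{00}$ and $f_{11}$. So we may overwrite either of $f_{01},f_{10}$ by a copy of the other, and we still have two compatible separations. We may also change $p_i$. As long as both costs are at most $L$ afterwards, the result is a conflict, by (S3) applied to the unchanged slices $f_{00}$ and $f_{11}$.

If $\gamma/v<u/\gamma$, copy the cheaper of $f_{01},f_{10}$ over the other, and choose the new ratio $p_i/q_i$ strictly between these two numbers. Both costs are then less than $L$, contradicting optimality. So equality holds throughout (3). In particular,
$$c_{01}=c_{10},\qquad u=\alpha p_i/q_i,\qquad v=\alpha q_i/p_i. \tag{4}$$

By (4), the derivative of the pair of costs with respect to $p_i$ is
$$(u+\alpha,\,-\alpha-v)=\alpha\,(1/q_i,\,-1/p_i).$$
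If $p_i\ne p_{i'}$, the corresponding two vectors are linearly independent. A suitable small change of $(p_i,p_{i'})$ then lowers both costs and preserves the signs, which is again a contradiction. Hence all the $p_i$ are equal to some $p\in(0,1)$.

**Step 3: symmetrisation.** Fix this measure $\mu$. Encode a compatible pair $(f_0,f_1)$ by the function $g$ on $\{0,1\}^{r+1}$ with $g(x,j)=f_j(x)$. Let $\mathcal N$ be the nonempty set of functions that encode normalised optimal conflicts with measure $\mu$.

For $i\in[r]$, define maps $\phi_i,\psi_i$ from $\{0,1\}^{r+1}$ to itself. The map $\phi_i$ rearranges the pair $(x_i,x_{r+1})$ into increasing order, and $\psi_i$ rearranges it into decreasing order. Both fix the other coordinates.

For $g\in\mathcal N$, the functions $g\circ\phi_i$ and $g\circ\psi_i$ are exactly the results of the two copying operations in Step 2. By (4) these operations do not change the costs, so they produce optimal conflicts. Each leaves one of $f_0,f_1$ unchanged, so the new conflicts are still normalised. Thus $g\circ\rho\in\mathcal N$ for every composition $\rho$ of the maps $\phi_i,\psi_i$.

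One such composition sorts its input. For $j=r,r-1,\dots,1$ in turn, apply $\phi_1,\dots,\phi_j$ and then $\psi_j$. Round $j$ moves the largest of $x_1,\dots,x_j,x_{r+1}$ to position $j$, so the final output depends only on the number of ones in the input. Consequently there is a conflict with measure $\mu$ in which $f_0(x)$ and $f_1(x)$ depend only on $|x|$.

**Step 4: the symmetric case.** Let $\ell_m=\lfloor(m+1)p\rfloor$, which is a mode of $\mathrm{Bin}(m,p)$.

*Claim. Let $0\le m\le r$, and give $\{0,1\}^m$ the measure with all coordinates $\mathrm{Bernoulli}(p)$. If $x\mapsto h(|x|)$ is a separation of cost less than $b_m$, then its sign is $h(\ell_m)$.*

This is clear for $m=0$, so let $m\ge1$. Since $\mathbb P(\mathrm{Bin}(m,p)=\ell_m)\ge b_m$, we have $h(\ell_m)\ne0$. Some slice $x_m=a$ has cost less than $b_m\le b_{m-1}$. By (S3) and induction on $m$, the sign of the separation is $h(a+\ell_{m-1})$. The integers $a+\ell_{m-1}$ and $\ell_m$ differ by at most one, and $h$ is nonzero at both. By the definition of a separation, the two values agree. This proves the claim.

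Apply the claim to both separations from Step 3. Any $x$ with $|x|=\ell_r$ satisfies $f_0(x)=-1$ and $f_1(x)=1$, contradicting compatibility. This completes the proof of Theorems 3 and 4. ∎

## 4. The positive side contains a point of small weight

The next theorem will supply the fractional matchings.

**Theorem 5.** *Let $f$ be a separation of a box of dimension $r\ge1$, with $c(f,\mu)<b_r$ and $\sigma(f,\mu)=1$. For each $i$, let $X_i:\Omega_i\to[0,\infty)$ have $\mu_i$-mean at most $a$. Then there is a point $x$ with*
$$f(x)=1\qquad\text{and}\qquad\sum_{i=1}^rX_i(x_i)\le(r+1)a.$$

*Proof.* If $a=0$, this follows from (S2). Otherwise, by scaling and then adding nonnegative constants, we may assume that $a=1$ and that every $X_i$ has mean exactly $1$. Suppose that the conclusion fails.

Apply the two-point reduction to each $\mu_i$ in turn, preserving the mean of $X_i$ and not increasing the cost. As in Step 1 above, the sign is preserved, and we may assume that the box is $\{0,1\}^r$. We identify its points with subsets of $[r]$.

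Name the elements so that $w_i=X_i(1)-X_i(0)\ge0$, and put $p_i=\mu_i(1)$ and $q_i=1-p_i$. Then $X_i(1)=1+q_iw_i$ and $X_i(0)=1-p_iw_i$. In particular, $p_iw_i\le1$. Define
$$U(x)=\sum_{i\in x}q_iw_i,\qquad D(x)=\sum_{i\notin x}p_iw_i,$$
so that $\sum_iX_i(x_i)=r+U(x)-D(x)$.

Keeping $\mu$ and the $X_i$ fixed, choose a counterexample $f$ for which $A=f^{-1}(1)$ has as few points as possible. By (S2), $A$ is nonempty. Every $x\in A$ satisfies $U(x)>D(x)+1$. Hence $U(x)>0$, so $x\ne\varnothing$, and
$$U(x)>D(x)+p_iw_i=D(x\setminus\{i\})\qquad\text{for all }i\in x. \tag{5}$$

Let $P$ consist of the members of $A$ of minimum size $\ell$, and let $Q=\{x\setminus\{i\}:x\in P,\ i\in x\}$. The points of $Q$ lie outside $A$ and are adjacent to points of $A$, so $f=0$ on $Q$. Since $\mu(y\cup\{i\})q_i=\mu(y)p_i$ for $i\notin y$, we have
$$
\mu(P)=\sum_{x\in P}\sum_{i\in x}\frac{\mu(x)q_iw_i}{U(x)}
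=\sum_{y\in Q}\mu(y)\sum_{\substack{i\notin y\\ y\cup\{i\}\in P}}\frac{p_iw_i}{U(y\cup\{i\})}
\le\mu(Q). \tag{6}
$$
For the last inequality, note that in each inner sum the numerators total at most $D(y)$, while every denominator exceeds $D(y)$ by (5).

Define $f'$ to be $0$ on $P$, to be $-1$ on $Q$, and to equal $f$ elsewhere. Points with $f'=1$ have size at least $\ell+1$, so none is adjacent to a point of $Q$. Thus $f'$ is a separation. It is compatible with $f$, and $c(f',\mu)\le c(f,\mu)$ by (6).

Theorem 4 now gives $\sigma(f',\mu)=1$. So $f'$ is a counterexample whose positive set is $A\setminus P$, contradicting the choice of $f$. ∎

## 5. Hamilton frameworks

We first state the embedding theorem from [7]. A $k$-graph without isolated vertices is *tightly connected* if any two edges are joined by a sequence of edges in which consecutive members share $k-1$ vertices. A *tight component* is an edge-maximal tightly connected subgraph. A *closed tight walk* is a cyclic sequence of vertices, with repetitions allowed, in which every $k$ consecutive terms form an edge. A *perfect fractional matching* is a nonnegative weighting of the edges with total weight $1$ at every vertex.

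A family $\mathcal G$ of $s$-vertex $k$-graphs has a *Hamilton framework* if each $G\in\mathcal G$ can be assigned an $s$-vertex subgraph $F(G)$ such that:

- **(F1)** $F(G)$ is a tight component of $G$;
- **(F2)** $F(G)$ has a perfect fractional matching;
- **(F3)** $F(G)$ contains a closed tight walk of length $1\bmod k$;
- **(F4)** $F(G)\cup F(G')$ is tightly connected whenever $G,G'\in\mathcal G$ are obtained from one $(s+1)$-vertex $k$-graph by deleting distinct vertices.

**Theorem 6** (Lang and Sanhueza-Matamala [7, Theorem 3.5], with $t=k$ and clusters of size one). *For all $k$ and $s$ there is $n_0$ such that the following holds. Let $\mathcal G$ be a family of $s$-vertex $k$-graphs with a Hamilton framework, and let $H$ be a $k$-graph on $n\ge n_0$ vertices. Suppose that every set of $2k$ vertices lies in at least $(1-s^{-2})\binom{n-2k}{s-2k}$ sets $S$ of size $s$ with $H[S]\in\mathcal G$. Then $H$ has a tight Hamilton cycle.*

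From now on fix $1\le d<k$ and put $r=k-d$. An *extension* of a supported set $T$ is a vertex $v\notin T$ such that $T\cup\{v\}$ is supported. For $\varepsilon>0$, call a $k$-graph on $s$ vertices *$\varepsilon$-good* if:

- **(G1)** it has no isolated vertices, so every vertex is an extension of the empty set;
- **(G2)** every supported set $T$ with $1\le|T|<d$ has at least $(1-1/k+\varepsilon)s$ extensions;
- **(G3)** every supported $d$-set $T$ satisfies $r!\deg(T)\ge(1-b_r+\varepsilon)s^r$.

**Proposition 7.** *If $0<\varepsilon<1$ and $s>k/\varepsilon$, then the family of $\varepsilon$-good $k$-graphs on $s$ vertices has a Hamilton framework.*

*Proof.* Let $G$ be $\varepsilon$-good with vertex set $V$. Let $E\subseteq V^k$ be the set of all orderings of its edges. By a *component* of $E$ we mean a connected component under adjacency in the box $V^k$. A tuple is *supported* if its entries are distinct and form a supported set.

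**Selecting a component.** Let $t$ be a supported tuple of length $d$ or $d-1$, and let $m=r$ or $m=r+1$ respectively. Call a measure $\mu$ on $V^m$ *$t$-cheap* if
$$\mu\{x:(t,x)\notin E\}<b_r.$$
Each component $K$ of $E$ defines a separation of $V^m$ by
$$
f_{K,t}(x)=\begin{cases}1&\text{if }(t,x)\in K,\\-1&\text{if }(t,x)\in E\setminus K,\\0&\text{if }(t,x)\notin E.\end{cases}
$$

Given a $t$-cheap measure $\mu$, consider the points $(t,x)$ such that $\delta_x$ is joined to $\mu$ by a path of $t$-cheap measures. Descent provides one such point. Apply Theorem 3 to $f_{K,t}$, where $K$ is the component of that point. Since $b_r\le b_{m-1}$, all such points lie in $K$. We denote this component by $K(t,\mu)$. It is constant along paths of $t$-cheap measures.

Let $\lambda$ be the uniform distribution on $V$. For every supported $d$-tuple $u$, the measure $\lambda^r$ is $u$-cheap by (G3). Put $K_u=K(u,\lambda^r)$.

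**All the $K_u$ coincide.** Write $u=(t,v)$, where $t$ has length $d-1$. Directly from the definition, $K_u=K(t,\delta_v\times\lambda^r)$. Let $N$ be the set of extensions of $t$, and let $\nu$ be uniform on $N$.

Every $x$ with $(t,x)\in E$ lies in $N^{r+1}$. Moving each factor $\lambda$ linearly to $\nu$ therefore does not decrease the measure of any such $x$. This gives a $t$-cheap path from $\delta_v\times\lambda^r$ to $\delta_v\times\nu^r$. The same holds for every $v\in N$, so by averaging, $\rho\times\nu^r$ is $t$-cheap for every distribution $\rho$ on $N$. Moving $\delta_v$ linearly to $\nu$, we obtain
$$K_{(t,v)}=K(t,\nu^{r+1}). \tag{7}$$

Permutations of the $k$ coordinates preserve $E$ and adjacency, so they permute the components. By the definition of $K_u$,
$$\pi K_u=K_{\pi u}\quad\text{for every permutation $\pi$ of the first $d$ coordinates.} \tag{8}$$
The right-hand side of (7) does not depend on $v$. Together with (8), this shows that $K_u=K_{u'}$ whenever the supported $d$-tuples $u,u'$ differ in one coordinate.

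Now let $u,u'$ be arbitrary supported $d$-tuples. Every supported $(d-1)$-set has more than $s/2$ extensions. So for $i=1,\dots,d$ in turn, we can replace the $i$th entries of both tuples by a common vertex while keeping both supported. At the end the tuples are equal. Hence all the $K_u$ are one component, which we call $K$.

**Symmetry and (F1).** By (8), $K$ is invariant under permutations of the first $d$ coordinates. By (7), it is invariant under permutations of the last $r+1$ coordinates, since these preserve $\nu^{r+1}$. The two sets of coordinates overlap, so $K$ is invariant under all permutations.

Let $F(G)$ consist of the edges whose orderings lie in $K$. Two distinct edges share $k-1$ vertices exactly when they have adjacent orderings, so $F(G)$ is a tight component. Every supported $d$-tuple begins a member of $K$. By (G1), $F(G)$ therefore covers $V$.

**(F2).** Suppose that $F(G)$ has no perfect fractional matching. By Farkas' lemma there is $y:V\to\mathbb R$ with negative total sum and with nonnegative sum on every edge of $F(G)$. After adding a positive constant to $y$, we have
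$$\sum_{v\in V}y(v)=0,\qquad\sum_{v\in e}y(v)>0\quad\text{for all }e\in F(G).$$
Let $y_0$ be the minimum value of $y$. Let $\theta$ be the $\lceil s/k\rceil$th smallest value, counted with multiplicity. At least $s/k$ vertices have $y\le\theta$, and fewer than $s/k$ have $y<\theta$. By (G1) and (G2) we can greedily choose a supported tuple $u=(u_1,\dots,u_d)$ with $y(u_1)=y_0$ and $y(u_i)\le\theta$ for all $i$.

Put $X(v)=\max\{y(v)-\theta,0\}$ and $a=-\theta+(\theta-y_0)/k$. Then
$$0\le\mathbb E_\lambda X=-\theta+\mathbb E_\lambda\max\{\theta-y,0\}\le a.$$
Under $\lambda^r$, the separation $f_{K,u}$ has cost less than $b_r$, and it has sign $1$ because $K=K_u$. Theorem 5 gives a point $x$ with $(u,x)\in K$ and $\sum_iX(x_i)\le(r+1)a\le ka$. The sum of $y$ over the edge $(u,x)$ is then at most
$$y_0+(k-1)\theta+\sum_iX(x_i)\le y_0+(k-1)\theta+ka=0,$$
a contradiction.

**(F3).** If $x,x'\in K$ are adjacent, then every $k$ consecutive terms of the concatenation $xx'$ form the edge underlying $x$ or the edge underlying $x'$. Take any $(v_1,\dots,v_k)\in K$. By symmetry and connectedness, there is a sequence
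$$x^0=(v_1,\dots,v_k),\quad x^1,\quad\dots,\quad x^M=(v_k,v_1,\dots,v_{k-1})$$
in $K$ whose consecutive members are adjacent. The cyclic sequence $x^0x^1\cdots x^Mv_k$ is a closed tight walk in $F(G)$ of length $(M+1)k+1$.

**(F4).** Let $G,G'$ be as in (F4). They agree on their common vertex set $V_0$, which has size $s-1$. Using (G1) and (G2), choose a $d$-tuple $u$ in $V_0$ that is supported in $G$. The number of $x\in V_0^r$ completing $u$ to an edge is at least
$$(1-b_r+\varepsilon)s^r-rs^{r-1}>(1-b_r)s^r.$$
These edges belong to both $G$ and $G'$.

Let $\lambda_0$ be uniform on $V_0$. In either graph, move each factor of the uniform measure linearly to $\lambda_0$. Every point of $V_0^r$ has measure at least $s^{-r}$ throughout, so this path is $u$-cheap. Then follow the same descent from $\lambda_0^r$ in both graphs, ending at $\delta_x$, say. The edge underlying $(u,x)$ lies in both $F(G)$ and $F(G')$, so their union is tightly connected. ∎

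## 6. Proofs of Theorems 1 and 2

Both upper bounds follow from one statement.

**Theorem 8.** *For every $0<\varepsilon<1$, every $2\varepsilon$-good $k$-graph $H$ with sufficiently many vertices has a tight Hamilton cycle.*

*Proof.* Choose $s$ large in terms of $k$ and $\varepsilon$, and let $n=|V(H)|$ be large in terms of $s$. By Theorem 6 and Proposition 7, it suffices to show the following. For each $2k$-set $R$, a uniformly random $s$-set $S\supseteq R$ induces an $\varepsilon$-good $k$-graph with probability at least $1-s^{-2}$.

Write $R=\{v_1,\dots,v_{2k}\}$, and choose $v_{2k+1},\dots,v_s$ independently and uniformly from $V(H)$. Fix $I\subseteq[s]$ of size $j$, where $1\le j\le d$. Condition on $(v_i)_{i\in I}$, and suppose that these vertices form a supported $j$-set $T$ of $H$. Call the indices outside $I\cup[2k]$ *free*. There are at least $s-3k$ of them. We claim that each of the following statements fails with probability at most $e^{-\kappa s}$, where $\kappa=\kappa(k,\varepsilon)>0$.

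1. Some $k-j$ vertices with free indices complete $T$ to an edge.
2. If $j<d$, then $v_i$ is an extension of $T$ in $H$ for at least $(1-1/k+\varepsilon)s$ free indices $i$.
3. If $j=d$, then at least $(1-b_r+\varepsilon)s^r$ ordered $r$-tuples of distinct free indices complete $T$ to an edge.

For statement 1, conditions (G2) and (G3), together with $b_r\le b_1=1/2$, show that $k-j$ independent uniform vertices complete $T$ with probability at least $2^{-k}$. The free indices contain linearly many disjoint groups of size $k-j$, and these groups are independent.

In statements 2 and 3, the expected counts exceed the required bounds by at least $\varepsilon s/2$ and $\varepsilon s^r/2$ respectively. Changing one vertex changes the counts by at most $1$ and $rs^{r-1}$ respectively. The bounded differences inequality [11] now gives the claim.

There are at most $ds^d$ choices of $I$. So with probability at least $1-\frac12s^{-2}$, statements 1–3 hold for every $I$ that gives a supported set. The vertices $v_1,\dots,v_s$ are distinct with probability at least $1/2$. Conditioned on this, they form a uniformly random $s$-set $S\supseteq R$, and the statements all hold with probability at least $1-s^{-2}$.

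When they hold, statement 1 shows that a subset of $S$ of size at most $d$ is supported in $H[S]$ exactly when it is supported in $H$. This gives (G1) for $H[S]$. Statements 2 and 3 then give (G2) and (G3). ∎

*Proof of Theorem 1.* Let $\eta>0$, let $n$ be large, and suppose that $\delta_d(H)\ge(1-b_r+\eta)\binom{n-d}r$. Every set of at most $d$ vertices is supported, so $H$ is $2\varepsilon$-good for some $\varepsilon=\varepsilon(\eta,k)>0$. Theorem 8 gives a tight Hamilton cycle. The lower bound was shown in Section 2. ∎

*Proof of Theorem 2.* Let $\eta>0$ and let $n$ be large. Suppose that $H$ has no isolated vertices and that
$$\delta_d^+(H)\ge\big(\max\{1-b_r,(1-1/k)^r\}+\eta\big)\binom{n-d}r.$$
Let $T$ be a supported set of size less than $d$, and choose a supported $d$-set $T'\supseteq T$. Let $N$ be the set of extensions of $T'$. Each member of $N$ is also an extension of $T$, and
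$$|N|^r\ge r!\deg(T')\ge\big((1-1/k)^r+\eta/2\big)n^r.$$
Hence $H$ is $2\varepsilon$-good for some $\varepsilon=\varepsilon(\eta,k)>0$, and Theorem 8 applies. The two constructions in Section 2 give the lower bound. ∎

**Remark.** Under the hypotheses of Theorem 6, the full statement of [7, Theorem 3.5] provides every $n$-vertex blow-up of a tight cycle with clusters of size at most $(\log\log n)^c$, for some $c=c(k,s)>0$. The thresholds in Theorems 1 and 2 therefore also force all of these spanning subgraphs.
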